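\documentclass[11pt, reqno]{amsart}

\usepackage[margin=1.0in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hel}{\mathcal{H}}
\newcommand{\pa}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wto}{\rightharpoonup}

\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\BS}{BS}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Optimal domains for the first curl eigenvalue]
{On the nonexistence of optimal Lipschitz domains for the first curl eigenvalue}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no bounded Lipschitz domain in $\R^3$ minimizes the first positive
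eigenvalue of the curl operator among domains of the same volume. No symmetry or
topological assumption is made. The eigenfield of an optimal domain is a steady
Euler flow whose vorticity is tangent to a free boundary. We use this to construct
a single-valued velocity potential on the boundary, and show that the domain must
have a cusp at each extremum of the potential. We also show that the infimum equals
the optimal constant in the isoperimetric problem for helicity, and that it is
attained after relaxation.
\end{abstract}

\maketitle

\section{Introduction}

A Beltrami field in a bounded domain $\Omega\subset\R^3$ is a solution of
\begin{equation}\label{beltrami}
 \curl u=\lambda u,\quad \div u=0\quad\text{in }\Omega,
 \qquad u\cdot n=0\quad\text{on }\pa\Omega,
\end{equation}
where $\lambda$ is a constant and $n$ is the unit normal. Such a field is a steady
solution of Euler's equations with pressure $p=\mathrm{const}-\frac12|u|^2$. It is
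also a force-free magnetic field. If $\Omega$ is not simply connected,
\eqref{beltrami} needs a side condition, and the standard one is that $u$ has no flux:
\begin{equation}\label{noflux}
 \int_\Omega u\cdot f\,dx=0\quad\text{for every } f\in L^2(\Omega)
 \text{ with }\curl f=0 .
\end{equation}
With this condition, curl is self-adjoint with discrete spectrum \cite{YG}. We write
$\mu(\Omega)$ for its first positive eigenvalue. The Faber--Krahn problem for curl
asks whether some domain minimizes $\mu$ among all domains of a given volume.

The number $\mu(\Omega)$ is the best constant in the bound of helicity by energy,
which goes back to Woltjer \cite{W} and Arnold \cite{A}. This gives a definition for
every bounded open set. Let $\V$ be the space of divergence-free fields in
$L^1\cap L^2(\R^3)$. The Biot--Savart potential and the helicity of $v\in\V$ are
\begin{equation}\label{bsdef}
 \BS v(x)=\frac1{4\pi}\int_{\R^3}v(y)\times\frac{x-y}{|x-y|^3}\,dy,
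 \qquad \Hel(v)=\int_{\R^3}v\cdot\BS v\,dx .
\end{equation}
Let $\V(\Omega)$ consist of the fields in $\V$ which vanish almost everywhere outside
$\Omega$. Let $\K(\Omega)\subset\V(\Omega)$ be the closure of
$\curl C_c^\infty(\Omega;\R^3)$ in $L^2$, which is exactly the space defined by
\eqref{noflux}. Then
\begin{equation}\label{munu}
 \frac1{\mu(\Omega)}=\max_{0\ne v\in\K(\Omega)}\frac{\Hel(v)}{\|v\|_{L^2}^2},
 \qquad\text{and we also define}\qquad
 \frac1{\nu(\Omega)}=\max_{0\ne v\in\V(\Omega)}\frac{\Hel(v)}{\|v\|_{L^2}^2}.
\end{equation}
Clearly $\nu\le\mu$, and both quantities scale like an inverse length. Minimizing
$\nu$ at fixed volume is the isoperimetric problem for helicity.

These shape problems originate with Cantarella--DeTurck--Gluck--Teytel \cite{CDGT},
who studied $\nu$. They showed that on a smooth optimal domain the eigenfield has
constant nonzero length on the boundary, so that the boundary consists of tori. They
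suggested that the optimal shape is in fact singular, namely a solid torus whose hole
has shrunk to a point. For $\mu$, Enciso--Peralta-Salas \cite{EP} obtained similar
necessary conditions. They proved that there is no \emph{axisymmetric} optimal domain
of class $C^{2,\alpha}$, under a further assumption which holds, for example, when
the cross-section is convex. See \cite{G1} for related results on Riemannian manifolds.

Existence is known in restricted classes. Enciso--Gerner--Peralta-Salas \cite{EGP}
proved that $\mu$ has a minimizer among convex domains, and that this minimizer is
not analytic. They also treated uniformly H\"older domains in a box, and Gerner
\cite{G2} treated $\nu$ under a uniform ball condition. To our knowledge, it has
remained open whether the unrestricted problem for $\mu$ has a smooth solution.

Our main theorem shows that it does not even have a Lipschitz solution. Throughout,
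a \emph{smooth domain} is a bounded connected open set with $C^\infty$ boundary, and
$\Omega$ is nonempty.

\begin{theorem}\label{mainthm}
Let $\Omega\subset\R^3$ be a bounded open set with Lipschitz boundary, and let
$\ve>0$. There is a smooth domain $O$ such that
\begin{equation}
 |O|=|\Omega|,\qquad |O\,\triangle\,\Omega|<\ve,\qquad \mu(O)<\mu(\Omega).
\end{equation}
In particular, no bounded Lipschitz domain minimizes $\mu$ at fixed volume.
\end{theorem}

We deduce this from a result which describes the singularities that an optimal set
must have. We call a bounded open set $\Omega$ \emph{locally optimal for $\mu$} if,
for some $\ve>0$, we have $\mu(\Omega)\le\mu(O)$ for all smooth domains $O$ with
$|O|=|\Omega|$ and $|O\triangle\Omega|<\ve$. The definition for $\nu$ is the same.
A point $x_0\in\pa\Omega$ is a \emph{cusp point} if
\begin{equation}\label{cusp}
 \lim_{r\to0}\frac{|\Omega\cap B_r(x_0)|}{|B_r(x_0)|}
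 \quad\text{exists and equals $0$ or $1$.}
\end{equation}
We will assume that the exterior $E=\R^3\setminus\overline\Omega$ is locally
quasiconvex, in the following sense.
\begin{itemize}
\item[(Q)] Every $x_0\in\pa\Omega$ lies in $\overline E$, and there are $r,C>0$,
depending on $x_0$, such that any $x,y\in E\cap B_r(x_0)$ can be joined by a path in
$E$ of length at most $C|x-y|$.
\end{itemize}
This holds for Lipschitz domains, and it also allows inward and outward cusps of
revolution.

\begin{theorem}\label{cuspthm}
Let $\Omega$ be a bounded open set satisfying \textup{(Q)}. Suppose that either
\begin{enumerate}
\item $\Omega$ is locally optimal for $\mu$, or
\item $\Omega$ is locally optimal for $\nu$ and $E$ is simply connected.
\end{enumerate}
Then $\pa\Omega$ contains at least two cusp points.
\end{theorem}

Our last result shows that the two shape problems have the same value, and that this
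value is attained if the domain is replaced by a density $0\le\theta\le1$. Define
\begin{equation}\label{Fdef}
 \E(v)=\int_{\R^3}F(|v|)\,dx,\qquad
 F(s)=\inf_{0<\theta\le1}\frac12\Big(\frac{s^2}{\theta}+\theta\Big)
 =\begin{cases}s,&0\le s\le1,\\ \frac12(s^2+1),&s\ge1.\end{cases}
\end{equation}

\begin{theorem}\label{relaxthm}
Let $m$ be the infimum of $\mu(O)|O|^{1/3}$ over smooth domains. Then $m>0$, and
\begin{equation}\label{sameinf}
 m=\inf_\Omega\mu(\Omega)|\Omega|^{1/3}=\inf_\Omega\nu(\Omega)|\Omega|^{1/3},
\end{equation}
where $\Omega$ ranges over all bounded open sets. Moreover
\begin{equation}\label{sharp}
 m\,\Hel(v)\le3\Big(\frac{\E(v)}2\Big)^{4/3}\quad\text{for all }v\in\V,
\end{equation}
and equality holds for some $v\neq0$.
\end{theorem}

Some comments are in order. A reflection changes the sign of the helicity, so the same
results hold for the first negative eigenvalue. Since convex domains are Lipschitz,
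Theorem \ref{mainthm} shows that the convex minimizer of \cite{EGP} does not achieve
$m$. The competitors in Theorem \ref{mainthm} are close to $\Omega$ in measure, but
may have a different topology. We make no claim about local minimizers under small
smooth deformations, which are also considered in \cite{EP}.

We do not decide whether $m$ is attained by an open set with singular boundary.
Our results are compatible with the shape proposed in \cite{CDGT}, for which (Q) fails
at the pinch. Nor do we exclude a smooth toroidal minimizer of $\nu$. By
\eqref{sameinf} and Theorem \ref{mainthm}, its eigenfield would have to carry nonzero flux.

\subsection{Outline of the proof}

Suppose for this discussion that $\Omega$ is smooth and optimal. After normalization,
the eigenfield satisfies $|u|=1$ on $\pa\Omega$. The pressure $p=\frac12(1-|u|^2)$ then
vanishes on $\pa\Omega$, so $u$ is a steady solution of the \emph{free boundary} Euler
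equations. By \eqref{beltrami}, its vorticity is tangent to the free boundary.

The starting point is an idea from Ginsberg's work \cite{Gi} on water waves with
tangential vorticity. Where the boundary is the graph of a function $h$, the field
$U=(u_1,u_2)+u_3\nabla h$, evaluated on the graph, satisfies
\begin{equation}\label{closed}
 \pa_1U_2-\pa_2U_1=\sqrt{1+|\nabla h|^2}\;\curl u\cdot n=0 .
\end{equation}
Ginsberg splits the velocity into a harmonic gradient and a vortical part, and uses
\eqref{closed} to find a potential for the vortical part on the boundary. The sum
$\varphi$ of the two potentials then satisfies a Bernoulli equation, although the flow
is rotational. The identity \eqref{closed} also appears in \cite{CL}, and for Beltrami
fields it underlies the description of the boundary field lines in \cite{CDGT,EP}.

In our setting Bernoulli's equation reads $|\nabla_{\pa\Omega}\varphi|=1$, which cannot
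hold at a maximum of $\varphi$. There are two difficulties in using this.

The first is that $\varphi$ may be multivalued. Condition \eqref{noflux} removes its
periods on the cycles which bound inside $\Omega$, but not on those which bound outside.
We show that optimality removes these as well. To see why, take a large ball containing
$\overline\Omega$, and delete finitely many disjoint closed balls which fill almost all
of the part outside $\Omega$. What remains is simply connected, contains $\Omega$, and
has nearly the same volume. Thus the flux constraint can be dropped at no cost. The
additional variations that this allows force the remaining periods to vanish.

The second is that on a rough boundary $\varphi$ could have a conical maximum, and the
usual shape derivative is not available. We use instead finely layered competitors,
as in the work of Kohn--Strang \cite{KS} on optimal design, where the integrand $F$
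also arises. They show that $|u|\ge1$ in $\Omega$, and that $u$ extends to the exterior
as a curl-free field of length at most one. From this we prove that $|u|\to1$ at every
boundary point which is not a cusp point. A blow-up argument then shows that $\varphi$
has no extremum at such a point.

\section{Proof of the main theorem}\label{pfsec}

We first record some standard facts. For $v\in\V$ we have
$\BS v=\curl(-\Delta)^{-1}v$, and
\begin{equation}\label{bsfacts}
 \curl\BS v=v,\quad \div\BS v=0,\quad
 \|\nabla\BS v\|_{L^2}=\|v\|_{L^2},\quad \|\BS v\|_{L^2}\le C\|v\|_{L^{6/5}}.
\end{equation}
The operator $\BS$ is symmetric. Curl-free and divergence-free fields are orthogonal
in $L^2(\R^3)$, so
\begin{equation}\label{gauge}
 \Hel(\curl a)=\int a\cdot\curl a\,dx
 \quad\text{if } a\in H^1(\R^3)\text{ and }\curl a\in\V .
\end{equation}
By \eqref{bsfacts}, $\Hel$ is continuous on $L^1\cap L^2$, and
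\begin{equation}\label{lower}
 |\Hel(v)|\le C|\Omega|^{1/3}\|v\|_{L^2}^2\quad\text{for }v\in\V(\Omega).
\end{equation}
By Rellich's theorem, $\Hel(v_k)\to\Hel(v)$ if $v_k\wto v$ in $L^2$ and the supports
lie in a fixed ball. Taking $a=\chi\,(\sin x_3,\cos x_3,0)$ in \eqref{gauge}, with
$0\neq\chi\in C_c^\infty(\Omega)$, shows that $\K(\Omega)$ contains fields of positive
helicity. Hence both maxima in \eqref{munu} are positive and attained.

The next result supplies all of our competitors. We use the conventions $0/0=0$ and
$s/0=\infty$ for $s>0$.

\begin{prop}\label{approxprop}
Let $\theta:\R^3\to[0,1]$ be measurable and compactly supported, and let $v\in\V$
satisfy $\int|v|^2/\theta<\infty$. There are smooth domains $O_k$, contained in a fixed
ball, and fields $a_k\in C_c^\infty(O_k;\R^3)$ such that
\begin{equation}\label{approx}
 \one_{O_k}\overset{*}{\wto}\theta\ \text{ in }L^\infty,\qquad
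 \curl a_k\wto v\ \text{ in }L^2,\qquad
 \limsup_{k\to\infty}\int|\curl a_k|^2\le\int\frac{|v|^2}{\theta}.
\end{equation}
\end{prop}

Now let $\Omega$ be a bounded open set which is locally optimal for $\mu$ or for $\nu$.
Let $\lambda$ be $\mu(\Omega)$ or $\nu(\Omega)$ accordingly, and let $u$ be a
corresponding maximizer in \eqref{munu}. We regard $u$ as a field on $\R^3$ which
vanishes outside $\Omega$. We normalize $u$, and define its vortical part $w$, by
\begin{equation}\label{normal}
 \int|u|^2=\lambda\Hel(u)=3|\Omega|,\qquad w=\lambda\BS u .
\end{equation}
This notation is in force until the end of Section \ref{ellsec}.

\begin{prop}\label{elprop}
The field $w$ is continuous on $\R^3$. There is a continuous function
$\Phi\in H^1_{loc}(\R^3)$ such that $A=w+\nabla\Phi$ satisfies
\begin{equation}\label{el}
 A=u\ \text{ and }\ |A|\ge1\quad\text{a.e. in }\Omega,\qquad
 |A|\le1\quad\text{a.e. in }\R^3\setminus\Omega .
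\end{equation}
\end{prop}

Note that $\Phi$ is single-valued. We add to it a potential for $w$ on the boundary.

\begin{prop}\label{potprop}
Under the hypotheses of Theorem \ref{cuspthm}, there is a continuous function
$\varphi:\pa\Omega\to\R$ such that for every $x_0\in\pa\Omega$,
\begin{equation}\label{expansion}
 \varphi(x)-\varphi(x_0)=\Phi(x)-\Phi(x_0)+w(x_0)\cdot(x-x_0)+o(|x-x_0|)
\end{equation}
as $x\to x_0$ in $\pa\Omega$.
\end{prop}

These three propositions are proved in Section \ref{eqsec}. The last ingredient,
proved in Section \ref{ellsec}, takes the place of Bernoulli's equation.

\begin{prop}\label{extprop}
Under the same hypotheses, if $\varphi$ has a local maximum or a local minimum at
$x_0\in\pa\Omega$, then $x_0$ is a cusp point.
\end{prop}

\begin{proof}[Proof of Theorem \ref{cuspthm}]
The set $\pa\Omega$ is compact and contains more than one point. We can therefore
choose two distinct points at which $\varphi$ attains its maximum and its minimum.
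Both are cusp points by Proposition \ref{extprop}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
Near each boundary point, after a rotation, $\Omega=\{x_3<h(x_1,x_2)\}$ with $h$
Lipschitz. Two nearby points $x,y\in E$ can be joined in $E$ by going up to height
$\max(x_3,y_3)+\operatorname{Lip}(h)|x-y|$, then across, and then down. Hence (Q) holds.
Both $\Omega$ and $E$ contain a truncated cone with vertex at the boundary point, so
there are no cusp points. By Theorem \ref{cuspthm}, $\Omega$ is not locally optimal
for $\mu$, which is the assertion.
\end{proof}

\section{Derivation of the optimality conditions and the boundary potential}
\label{eqsec}

\subsection{Proof of Proposition \ref{approxprop}}

Fix a closed ball containing the support of $\theta$, and hence that of $v$. Fix an
open cube $Q$ containing this ball. All the domains below will lie in a fixed bounded
neighborhood of $Q$. The weak topologies in \eqref{approx} are metrizable on bounded
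sets. By a diagonal argument, it therefore suffices to prove the result for a sequence
of pairs $(v_j,\theta_j)$, supported in $\overline Q$, with
\[
 v_j\to v\text{ in }L^2,\qquad\theta_j\to\theta\text{ in }L^1,\qquad
 \limsup_{j\to\infty}\int\frac{|v_j|^2}{\theta_j}\le\int\frac{|v|^2}{\theta}.
\]

\emph{Step 1: reduction to piecewise constant data.}
Outside the ball, $\BS v$ is smooth and curl-free, so it equals $\nabla f$ for some $f$.
Let $\zeta$ be a smooth function which vanishes near the ball and equals one outside a
compact subset of $Q$. Then $a=\BS v-\nabla(\zeta f)$ belongs to $H_0^1(Q)$, and
$\curl a=v$.

Replacing $\theta$ by $\max(\theta,\delta)\one_Q$, we may assume that
$\theta\ge\delta>0$ on $Q$. We then approximate $a$ in $H_0^1(Q)$ by continuous
piecewise affine fields on fine regular triangulations, and $\theta$ by its averages on
the simplices. The integrals $\int|v|^2/\theta$ converge under this approximation
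because of the lower bound on $\theta$. So we may assume that $Q$ is divided into
finitely many simplices, on each of which $a$ is affine and $\theta$ is a constant in
$(0,1]$.

\emph{Step 2: concentrating the field in layers.}
Fix one of the open simplices $T$. Choose positively oriented orthonormal coordinates
in which $v=se_3$ on $T$. Let $T'\Subset T$ be a slightly smaller open simplex, and let
$\eta\in C_c^\infty(T)$ satisfy $0\le\eta\le1$ and $\eta=1$ on $T'$. Let $\chi$ be the
$1$-periodic function which equals $1$ on $[0,\theta)$ and $0$ on $[\theta,1)$. Let $g$
be a periodic Lipschitz function with $g'=\chi/\theta-1$. On $T$ we set
\[
 b_k=a+\frac sk\,\eta\,g(kx_1)\,e_2 .
\]
Doing this on every simplex gives a Lipschitz field $b_k$ supported in $\overline Q$.
On $T$,
\begin{equation}\label{layers}
 \curl b_k=s\Big(1-\eta+\frac{\eta\,\chi(kx_1)}{\theta}\Big)e_3+O(k^{-1}),
\end{equation}
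and the error term vanishes on $T'$. Hence $\curl b_k\wto v$, and
\begin{equation}\label{layerenergy}
 \limsup_{k\to\infty}\int_T|\curl b_k|^2
 \le\frac{s^2}{\theta}|T'|+\frac{s^2}{\theta^2}|T\setminus T'| .
\end{equation}

\emph{Step 3: removing the potential between the layers.}
The set $N_k=\{x\in T': kx_1\in(\theta,1)+\mathbb Z\}$ is a finite union of disjoint
convex open sets. On each of them $b_k$ is affine and curl-free, so $b_k=\nabla f_k$
on $N_k$ for a smooth function $f_k$. Choose $\zeta_k\in C_c^\infty(N_k)$ equal to one
on an open set $N_k'$ with $|N_k\setminus N_k'|<1/k$. Subtract $\nabla(\zeta_kf_k)$
from $b_k$, and do this on every simplex. The resulting field $\tilde b_k$ is Lipschitz,
has the same curl as $b_k$, and is supported in the compact set
\[
 C_k=\overline Q\setminus\bigcup_TN_k' .
\]
The weak-$*$ limit of $\one_{C_k}$ equals $\theta$ on each $T'$ and $1$ on each
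$T\setminus T'$.

Cover $C_k$ by finitely many small balls whose union has measure less than
$|C_k|+1/(2k)$, and join these balls by thin tubes. A connected open set can be exhausted
by smooth domains, so we obtain a smooth domain $O_k\supset C_k$ with
$|O_k\setminus C_k|<1/k$. Mollifying $\tilde b_k$ gives $a_k\in C_c^\infty(O_k;\R^3)$
with $\|\curl a_k-\curl b_k\|_{L^2}<1/k$. Finally we let each $T'$ increase to $T$.
By \eqref{layerenergy}, a diagonal sequence satisfies \eqref{approx}. \qed

\subsection{Proof of Proposition \ref{elprop}}

Since $\nu\le\mu$, in both cases there is an $\ve>0$ such that $\lambda\le\mu(O)$ for
all smooth domains $O$ with $|O|=|\Omega|$ and $|O\triangle\Omega|<\ve$. We claim that
\begin{equation}\label{relaxed}
 \lambda|\Omega|^{1/3}\,\Hel(v)\le
 \Big(\int\frac{|v|^2}\theta\Big)\Big(\int\theta\Big)^{1/3}
\end{equation}
for all $(v,\theta)$ as in Proposition \ref{approxprop} for which
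$\|\theta-\one_\Omega\|_{L^1}$ is small enough.

Indeed, let $O_k$ and $a_k$ be given by that proposition. Then $|O_k|\to\int\theta$, and
\[
 |O_k\triangle\Omega|=|O_k|+|\Omega|-2|O_k\cap\Omega|
 \longrightarrow\|\theta-\one_\Omega\|_{L^1}.
\]
Put $s_k=(|\Omega|/|O_k|)^{1/3}$. The domain $s_kO_k$ has volume $|\Omega|$, and
\[
 |s_kO_k\triangle\Omega|\le s_k^3|O_k\triangle\Omega|+|s_k\Omega\triangle\Omega| .
\]
Dilation is continuous in $L^1$, so this is less than $\ve$ when
$\|\theta-\one_\Omega\|_{L^1}$ is small and $k$ is large. Thus
$\lambda\le\mu(s_kO_k)=\mu(O_k)/s_k$, and so
$\lambda s_k\Hel(\curl a_k)\le\int|\curl a_k|^2$. Letting $k\to\infty$ proves
\eqref{relaxed}.

By \eqref{normal}, equality holds in \eqref{relaxed} for $(v,\theta)=(u,\one_\Omega)$.
We consider two variations of this pair, with $t>0$ small.

First take $v=u$ and $\theta=\one_\Omega-t\one_D$, where $D\subset\Omega$ is measurable.
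Differentiating the logarithm of the right-hand side of \eqref{relaxed} at $t=0$ gives
\[
 0\le\frac1{3|\Omega|}\int_D|u|^2-\frac{|D|}{3|\Omega|}.
\]
Since $D$ is arbitrary, $|u|\ge1$ almost everywhere in $\Omega$.

Next let $Z\in C_c^\infty(\R^3;\R^3)$ be divergence-free. Write
$\Omega^c=\R^3\setminus\Omega$, and take $v=u+tZ$ and
$\theta=\one_\Omega+t|Z|\one_{\Omega^c}$. Then
\begin{align*}
 \lambda\Hel(v)&=3|\Omega|+2t\int w\cdot Z+O(t^2),\\
 \int\frac{|v|^2}{\theta}&=3|\Omega|+2t\int u\cdot Z+t\int_{\Omega^c}|Z|+O(t^2),\\
 \int\theta&=|\Omega|+t\int_{\Omega^c}|Z| .
\end{align*}
Comparing the terms of order $t$ in \eqref{relaxed}, for both $Z$ and $-Z$, we find
\begin{equation}
 \Big|\int(w-u)\cdot Z\Big|\le\int_{\Omega^c}|Z| .
\end{equation}
By the Hahn--Banach theorem in $L^1(\Omega^c;\R^3)$, there is a measurable field $Y$,
with $|Y|\le1$ and $Y=0$ in $\Omega$, such that $\int(w-u-Y)\cdot Z=0$ for all such $Z$.
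Thus $u+Y-w\in L^2_{loc}$ is curl-free on all of $\R^3$, and it equals $\nabla\Phi$ for
some $\Phi\in H^1_{loc}(\R^3)$. Then $A=u+Y$, and \eqref{el} follows.

It remains to prove continuity. Since $u$ and $w$ are divergence-free on $\R^3$, we have
$\Delta\Phi=\div Y$ with $Y\in L^\infty$. The interior Calder\'on--Zygmund estimate
gives $\Phi\in W^{1,6}_{loc}$. Also $w\in H^1\subset L^6$, so $u=\one_\Omega A\in L^6$.
Applying the Calder\'on--Zygmund estimate to $w=\lambda\curl(-\Delta)^{-1}u$ gives
$w\in W^{1,6}$. Both $\Phi$ and $w$ are therefore continuous by Morrey's inequality. \qed

\subsection{Proof of Proposition \ref{potprop}}

The field $w$ is smooth and curl-free in $E$, because $\curl w=\lambda u$. This is the
form that \eqref{closed} takes on a rough domain. It uses the tangency of the vorticity
$\lambda u$ through the fact that its extension by zero is divergence-free.

We claim that $w=\nabla\psi$ in $E$ for a single-valued function $\psi$. This is clear
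if $E$ is simply connected. In the other case of Theorem \ref{cuspthm} we have
$u\in\K(\Omega)$, so $\curl a_k\to u$ in $L^2$ for some
$a_k\in C_c^\infty(\Omega;\R^3)$. Now
\[
 \BS(\curl a_k)=a_k+\nabla(-\Delta)^{-1}\div a_k
\]
is a gradient in $E$. By \eqref{bsdef}, these fields converge to $\BS u$ uniformly on
compact subsets of $E$. Hence $w$ has zero circulation around every loop in $E$, which
proves the claim.

Fix $x_0\in\pa\Omega$. For $x,y\in E$ near $x_0$, let $\gamma$ be a path from $y$ to $x$
as in (Q). Then
\begin{equation}\label{pathest}
 |\psi(x)-\psi(y)-w(x_0)\cdot(x-y)|
 =\Big|\int_\gamma(w-w(x_0))\cdot dl\Big|
 \le C|x-y|\,\sup_\gamma|w-w(x_0)| .
\end{equation}
The path lies within distance $|x-x_0|+C|x-y|$ of $x_0$. Since $w$ is continuous,
\eqref{pathest} shows that $\psi$ is Lipschitz in $E$ near $x_0$. So $\psi$ extends
continuously to $\overline E\supset\pa\Omega$. Letting $y\to x_0$ in \eqref{pathest} gives
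\[
 \psi(x)-\psi(x_0)=w(x_0)\cdot(x-x_0)+o(|x-x_0|)
\]
for $x\in E$, and by continuity for $x\in\overline E$. The function
$\varphi=(\Phi+\psi)|_{\pa\Omega}$ therefore satisfies \eqref{expansion}. \qed

\section{Elliptic estimates and the singularities of the free boundary}\label{ellsec}

In this section we prove Proposition \ref{extprop}. Let $x_0\in\pa\Omega$ be a point
which is not a cusp point, and translate so that $x_0=0$. The ratio in \eqref{cusp} is
continuous in $r$, so there are $c>0$ and $r_j\to0$ with
\begin{equation}\label{density}
 c\le\frac{|\Omega\cap B_{r_j}|}{|B_{r_j}|}\le1-c .
\end{equation}
We must show that $\varphi$ has neither a local maximum nor a local minimum at $0$.

\subsection{The speed at the boundary}

Set $G(\xi)=\frac12(|\xi|^2-1)_+$. By \eqref{el}, $u(x)$ is a subgradient of the convex
function $G$ at $A(x)$. So $\div u=0$ is an elliptic equation for $\Phi$ which
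degenerates where $|A|\le1$. As is usual for such equations (see e.g. \cite{CF}), we
regularize, and then study the part of the gradient outside the degenerate set.

\begin{lemma}\label{speedlem}
We have $\displaystyle\lim_{\rho\to0}\|A\|_{L^\infty(B_\rho)}\le1$.
\end{lemma}

\begin{proof}
Fix $\delta>0$, and a ball $B$ centered at $0$ on which $|w-w(0)|\le\delta$. The function
\[
 q=\big(|\nabla\Phi+w(0)|-1-2\delta\big)_+
\]
vanishes almost everywhere in $B\setminus\Omega$, by \eqref{el}. We first show that $q$
is subharmonic in $B$.

Let $\varrho_\ve$ be a nonnegative radial mollifier supported in $B_\ve$, and set
\[
 G_\ve=\varrho_\ve*G+\frac\ve2|\xi|^2,\qquad w_\ve=\varrho_\ve*w .
\]
Then $G_\ve$ is smooth, $\ve I\le D^2G_\ve\le C_\ve I$, and
\begin{equation}\label{Geps}
 G\le G_\ve\le G+C\ve(1+|\xi|^2),\qquad
 DG_\ve(\xi)=(1+\ve)\xi\quad\text{for }|\xi|>1+\ve .
\end{equation}
The field $w_\ve$ is smooth and divergence-free, and converges to $w$ uniformly on $B$.
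Let $\Phi_\ve$ minimize $\int_BG_\ve(w_\ve+\nabla\Phi_\ve)$ in $\Phi+H_0^1(B)$, and put
$A_\ve=w_\ve+\nabla\Phi_\ve$. Then $\div DG_\ve(A_\ve)=0$ in $B$. By difference
quotients $\Phi_\ve\in H^2_{loc}(B)$, and
\[
 \div\big(D^2G_\ve(A_\ve)(\nabla\pa_i\Phi_\ve+\pa_iw_\ve)\big)=0 .
\]
This is a uniformly elliptic equation for $\pa_i\Phi_\ve$ in divergence form, with
bounded coefficients and bounded data. Its weak solutions are locally H\"older
continuous by the De Giorgi--Nash theorem \cite[Theorem 8.24]{GT}. Hence
\[
 q_\ve=\big(|\nabla\Phi_\ve+w(0)|-1-2\delta\big)_+
\]
is continuous in $B$. For small $\ve$ we have $|A_\ve|>1+\ve$ on the open set
$\{q_\ve>0\}$. By \eqref{Geps}, $\Phi_\ve$ is harmonic on this set, so $q_\ve$ is
subharmonic there. Since $q_\ve$ is continuous and nonnegative, it is subharmonic in
all of $B$.

We now let $\ve\to0$. By minimality and \eqref{Geps},
\[
 \int_BG(A_\ve)\le\int_BG_\ve(w_\ve+\nabla\Phi)\longrightarrow\int_BG(A).
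\]
Since $\div u=0$ and $\Phi_\ve-\Phi\in H_0^1(B)$, we also have
$\int_Bu\cdot(A_\ve-A)=\int_Bu\cdot(w_\ve-w)\to0$. Therefore
\begin{equation}\label{bregman}
 \limsup_{\ve\to0}\int_B\big(G(A_\ve)-G(A)-u\cdot(A_\ve-A)\big)\le0 .
\end{equation}
In $\Omega$ we have $u=A$ and $G(A)=\frac12(|A|^2-1)$, so the integrand is at least
$\frac12|A_\ve-A|^2$. Outside $\Omega$ the integrand equals $G(A_\ve)$. For small $\ve$
we have $G(A_\ve)\ge(|A_\ve|-1)_+\ge q_\ve$. Thus \eqref{bregman} shows that
$\nabla\Phi_\ve\to\nabla\Phi$ in $L^2(B\cap\Omega)$ and that $q_\ve\to0$ in
$L^1(B\setminus\Omega)$. It follows that $q_\ve\to q$ in $L^1(B)$, so $q$ is
subharmonic in the sense of distributions.

In particular $M(\rho)=\|q\|_{L^\infty(B_\rho)}$ is finite for small $\rho$. For
$x\in B_{r_j}$ we have $B_{r_j}\subset B_{2r_j}(x)\subset B_{3r_j}$. By
\eqref{density}, $q$ vanishes on a fraction at least $c/8$ of $B_{2r_j}(x)$. For large
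$j$ the mean value inequality now gives
\[
 M(r_j)\le\Big(1-\frac c8\Big)M(3r_j).
\]
Since $M$ is monotone, this forces $M(\rho)\to0$ as $\rho\to0$. Finally
$|A|\le q+1+3\delta$ in $B$, and $\delta$ was arbitrary.
\end{proof}

\subsection{Proof of Proposition \ref{extprop}}

With $r_j$ as in \eqref{density}, define
\[
 \Omega_j=r_j^{-1}\Omega,\qquad u_j(y)=u(r_jy),\qquad
 \Psi_j(y)=\frac{\Phi(r_jy)-\Phi(0)}{r_j}+w(0)\cdot y .
\]
Below, $o(1)$ denotes terms which tend to zero in $L^\infty_{loc}(\R^3)$. Since $w$ is
continuous, $\nabla\Psi_j(y)=A(r_jy)+o(1)$. By Lemma \ref{speedlem} and \eqref{el},
\begin{equation}\label{rescaled}
 |\nabla\Psi_j|\le1+o(1),\qquad |u_j|\le\one_{\Omega_j}+o(1),\qquad
 u_j\cdot\nabla\Psi_j=|u_j|^2+o(1)\ge\one_{\Omega_j}+o(1).
\end{equation}
Passing to a subsequence, $\Psi_j\to\Psi$ locally uniformly, where $\Psi$ is
$1$-Lipschitz and $\Psi(0)=0$. We may also assume that $u_j\to U$ and
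$\one_{\Omega_j}\to\theta$ weak-$*$ in $L^\infty_{loc}$. Then $\div U=0$ and
$|U|\le\theta$. In the sense of distributions,
\[
 u_j\cdot\nabla\Psi_j=\div(\Psi_ju_j)\longrightarrow\div(\Psi U)=U\cdot\nabla\Psi ,
\]
so \eqref{rescaled} gives $U\cdot\nabla\Psi\ge\theta$. Since $|\nabla\Psi|\le1$, it
follows that
\begin{equation}
 U\cdot\nabla\Psi=|U|=\theta,\qquad U=\theta\nabla\Psi .
\end{equation}

By \eqref{density}, the average of $\theta$ over $B_1$ lies in $[c,1-c]$. In particular
$U\ne0$. Lemma \ref{liouville} now shows that $\Psi(y)=e\cdot y$ for a unit vector $e$.
Then $U=\theta e$, and $\div U=0$ says that $\theta$ is invariant under translations in
the direction $e$. So the averages of $\theta$ over the two balls $B_1(\pm3e)$ also lie
in $[c,1-c]$.

For large $j$, each of these balls therefore meets both $\Omega_j$ and its complement.
Choose $y_j^\pm\in\pa\Omega_j\cap B_1(\pm3e)$. The points $r_jy_j^\pm$ belong to
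$\pa\Omega$ and tend to $0$. By \eqref{expansion},
\[
 \frac{\varphi(r_jy_j^\pm)-\varphi(0)}{r_j}=\Psi_j(y_j^\pm)+o(1)=e\cdot y_j^\pm+o(1).
\]
Since $e\cdot y_j^+\ge2$ and $e\cdot y_j^-\le-2$, the function $\varphi-\varphi(0)$
takes both signs in every neighborhood of $0$. \qed

\section{The relaxed problem}\label{relsec}

We now prove Theorem \ref{relaxthm}. The function $F$ is convex and nondecreasing, with
$\max(s,s^2/2)\le F(s)\le s+s^2/2$ and $F'(s)\le1+s$. Hence $\E$ controls the norm of
$L^1\cap L^2$, and is uniformly continuous on bounded subsets of that space.

Fix $\eta\in C_c^\infty(B_2)$ with $0\le\eta\le1$ and $\eta=1$ on $B_1$, and write
$\eta_R(x)=\eta(x/R)$.

\begin{lemma}\label{cutlem}
Let $v\in\V$ and $a=\BS v$. Then $\nabla\eta_R\times a\to0$ in $L^1\cap L^2$ as
$R\to\infty$. In particular $\curl(\eta_Ra)\to v$ in $L^1\cap L^2$.
\end{lemma}

\begin{proof}
The convergence in $L^2$ is clear since $a\in L^2$. Testing $\div v=0$ with $x_i\eta_R$
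and letting $R\to\infty$ shows that $\int v=0$. With $\kappa(x)=x/|x|^3$, we therefore have
\[
 \|\nabla\eta_R\times a\|_{L^1}\le C\int|v(y)|
 \Big(\frac1R\int_{R<|x|<2R}|\kappa(x-y)-\kappa(x)|\,dx\Big)dy .
\]
The quantity in parentheses is bounded uniformly in $y$ and $R$, and it tends to zero
for each $y$. The result follows by dominated convergence.
\end{proof}

\subsection{The sharp inequality}

By \eqref{lower}, $m>0$. In the setting of Proposition \ref{approxprop} we have
$m\Hel(\curl a_k)\le|O_k|^{1/3}\int|\curl a_k|^2$, and so in the limit
\begin{equation}\label{globalrelaxed}
 m\,\Hel(v)\le\Big(\int\frac{|v|^2}\theta\Big)\Big(\int\theta\Big)^{1/3}.
\end{equation}
Taking $\theta=\one_\Omega$ gives
$m\le\nu(\Omega)|\Omega|^{1/3}\le\mu(\Omega)|\Omega|^{1/3}$ for every bounded open set
$\Omega$. This proves \eqref{sameinf}.

If $v\in\V$ has compact support, take instead $\theta=\min(|v|,1)$. The two integrals in
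\eqref{globalrelaxed} then have sum $2\E(v)$. Since $st^{1/3}\le3((s+t)/4)^{4/3}$ for
$s,t\ge0$, we obtain \eqref{sharp}. By Lemma \ref{cutlem}, it extends to all $v\in\V$.

The constant cannot be improved. Indeed, let $v$ be a first eigenfield of a smooth domain
$O$, with $\int|v|^2=3|O|$. Then $\E(v)\le2|O|$ and $\Hel(v)=3|O|/\mu(O)$, so
\[
 \mu(O)|O|^{1/3}\,\Hel(v)\ge3\big(\E(v)/2\big)^{4/3}.
\]

\subsection{Existence of an extremal}

We use the concentration-compactness method of Lions \cite{L}. Let
$S=3\cdot2^{-4/3}/m$, which we have just seen is the supremum of $\Hel/\E^{4/3}$. This
ratio is unchanged when $v(x)$ is replaced by $v(x/\ell)$. So there are $v_k\in\V$ with
$\E(v_k)=1$ and $\Hel(v_k)\to S$.

The fields $a_k=\BS v_k$ are bounded in $H^1$. Since
$\Hel(v_k)\le\|v_k\|_{L^{4/3}}\|a_k\|_{L^4}$, their $L^4$ norms are bounded below.
Summing the Sobolev inequality over the unit lattice cubes $Q$ gives
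\[
 \|a_k\|_{L^4}^4\le C\sup_Q\|a_k\|_{L^4(Q)}^2\,\|a_k\|_{H^1}^2 .
\]
After translating and passing to a subsequence, we therefore have $a_k\wto a\ne0$ in
$H^1$, with strong convergence in $L^4_{loc}$. Then $v_k\wto v=\curl a$ in $L^2$. By
convexity $\sigma=\E(v)\le1$, so $v\in\V$. As $a\in L^2$ is divergence-free, $a=\BS v$.
In particular $v\neq0$ and $\sigma>0$.

Consider the part of $v_k$ far from the origin:
\[
 v_{k,R}=\curl\big((1-\eta_R)a_k\big)=(1-\eta_R)v_k-\nabla\eta_R\times a_k .
\]
We write $o_R(1)$ for terms which tend to zero as $R\to\infty$. By \eqref{gauge},
$\Hel(v_{k,R})=\int(1-\eta_R)^2a_k\cdot v_k$, so
\[
 \lim_{k\to\infty}\big(\Hel(v_k)-\Hel(v_{k,R})\big)
 =\int\big(1-(1-\eta_R)^2\big)\,a\cdot v=\Hel(v)+o_R(1).
\]
For fixed $R$ we have $\nabla\eta_R\times a_k\to\nabla\eta_R\times a$ in $L^1\cap L^2$.
By Lemma \ref{cutlem}, the uniform continuity of $\E$, and lower semicontinuity on $B_R$,
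\[
 \limsup_{k\to\infty}\E(v_{k,R})
 \le\limsup_{k\to\infty}\int_{|x|>R}F(|v_k|)+o_R(1)\le1-\sigma+o_R(1).
\]
We apply \eqref{sharp} to $v_{k,R}$ and to $v$, and let $k\to\infty$ and then
$R\to\infty$. This gives
\[
 S\le\Hel(v)+S(1-\sigma)^{4/3}\le S\big(\sigma^{4/3}+(1-\sigma)^{4/3}\big).
\]
Since $0<\sigma\le1$, it follows that $\sigma=1$ and $\Hel(v)=S$. This completes the
proof of Theorem \ref{relaxthm}. \qed

\appendix

\section{A rigidity lemma for Lipschitz functions}

The following lemma was used in Section \ref{ellsec}. Its hypotheses are those of a
Monge--Kantorovich system without sources, and the last step of the proof is the
familiar comparison with Busemann functions.

\begin{lemma}\label{liouville}
Let $\Psi:\R^3\to\R$ be $1$-Lipschitz. Suppose that there is a nonzero
$U\in L^\infty(\R^3;\R^3)$ with $\div U=0$ and $U\cdot\nabla\Psi=|U|$ almost everywhere.
Then $\Psi(y)=\Psi(0)+e\cdot y$ for a unit vector $e$.
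\end{lemma}

\begin{proof}
For $t\ge0$ set
\[
 P(t,y)=\max_{|z-y|\le t}\Psi(z),\qquad f(t,y)=\Psi(y)+t-P(t,y).
\]
These functions are Lipschitz, and $0\le f\le t$. For $s>0$ and every unit vector
$\omega$ we have $P(t+s,y)\ge P(t,y+s\omega)$. Hence $\pa_tP\ge|\nabla P|$ almost
everywhere, and
\[
 |U|\,\pa_tf=|U|-|U|\,\pa_tP\le U\cdot\nabla\Psi-U\cdot\nabla P=U\cdot\nabla f .
\]
Let $I(t)=\int|U|\,f(t,y)\,e^{-|y|}\,dy$. Since $\div U=0$, for almost every $t$,
\[
 I'(t)\le\int e^{-|y|}\,U\cdot\nabla f\,dy=-\int f\,U\cdot\nabla e^{-|y|}\,dy\le I(t).
\]
As $I(0)=0$, Gr\"onwall's inequality gives $I=0$. Fix $y_0$ in the essential support of
$U$. By continuity, $f(t,y_0)=0$ for all $t$. The same argument applies to $(-\Psi,-U)$.

Thus for each $t>0$ there are points $z_\pm$ with $|z_\pm-y_0|\le t$ and
$\Psi(z_\pm)=\Psi(y_0)\pm t$. The Lipschitz bound forces $|z_+-z_-|\ge2t$, so
$z_\pm=y_0\pm te_t$ for a unit vector $e_t$. Using the Lipschitz bound again, for every $y$,
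\[
 t-|y-y_0-te_t|\le\Psi(y)-\Psi(y_0)\le|y-y_0+te_t|-t .
\]
Let $t\to\infty$ along a sequence for which $e_t\to e$. Both bounds converge to
$e\cdot(y-y_0)$, which proves the lemma.
\end{proof}

\end{document}
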